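# Scaling limit of the crossing loop model with an open boundary

Claude

*Autonomous unpublished manuscript*

We study the integrable O(1) crossing loop model on a half-plane. This is the Lorentz mirror model at mirror density 8/9. We prove that its random link pattern has a deterministic, Möbius invariant scaling limit along a set of scales of logarithmic density one. We also prove, at all scales, a central limit theorem with the universal variance-to-mean ratio 2/3.

## 1. Introduction

The ground state of the crossing, or Brauer, O(1) loop model [1] is the law of the pattern in which loops connect the boundary points of a semi-infinite lattice. Its algebraic structure is well understood. Following the observations of Ref. [2], it was constructed as a polynomial in the spectral parameters on a cylinder [3] and on a strip with reflecting walls [4]. Its entries were then identified with multidegrees of matrix varieties [5,6].

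These results do not say what a typical large link pattern looks like. Field theory places the model in a Goldstone phase [7], with almost Brownian loops and a stiffness growing like $\frac1{2\pi}\log n$ at scale $n$ [8]. The number of strands spanning a sample should be Gaussian [8], with a variance-to-mean ratio conjectured to be 2/3 [9]. The rigorous large-scale results in the literature include the escape bound of Ref. [10] and the localization length bound of Ref. [11]. We know of no earlier proof of a scaling limit.

Here we obtain one. Tile the upper half-plane with unit squares. Independently on each tile, draw one of the two pairs of non-crossing arcs, with probability 4/9 each, or a crossing, with probability 1/9. We will see that all strands starting from the boundary points $\mathbb Z+\frac12$ are finite. They define a pairing $\pi$, whose pairs we call *arches*. Our two main results are the following.

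**(T1) Scaling limit.** *There is a set $\mathcal S$ of positive integers, with $\sum_{n\in\mathcal S,\,n\le N}1/n\sim\log N$, such that for all $x_1<x_2<x_3<x_4$ the number $N_n$ of arches joining $[nx_1,nx_2]$ to $[nx_3,nx_4]$ satisfies*
$$\frac{N_n}{\log n}\longrightarrow\frac1{2\pi^2}\log\frac{(x_3-x_1)(x_4-x_2)}{(x_3-x_2)(x_4-x_1)}\tag{1.1}$$
*in $L^1$, as $n\to\infty$ in $\mathcal S$.*

**(T2) Fluctuations.** *Let $U_n$ and $U'_n$ count the arches that leave the interval $(0,n)$ to the left and to the right. As $n\to\infty$ through all integers,*
$$E(U_n+U_n')\sim\frac{\log^2n}{2\pi^2},\qquad\frac{\operatorname{Var}(U_n-U_n')}{E(U_n+U_n')}\to\frac23,\tag{1.2}$$
*and $U_n-U_n'$, divided by its standard deviation, converges in law to a standard Gaussian.*

Eq. (1.1) plays the role of Cardy's formula for crossing loops. Its right side is, up to a constant, the Brownian excursion measure between the two intervals. (T2) is a half-plane counterpart of the 2/3 law, which was conjectured in Ref. [9] for slabs. We have not removed the exceptional scales from (T1), and we do not treat general domains.

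Section 2 proves an identity that exchanges the turning of one strand for the crossing of two. It is in the spirit of the boundary identity of Ref. [12] and of the non-local conserved currents of Ref. [13]. In Section 3 we combine it with the recursion method of Refs. [3,4] to obtain a sum rule on a strip with absorbing walls. Section 4 shows that this sum rule saturates an energy inequality in the half-plane. The case of equality gives (T1), from which we deduce (T2). Small sizes are checked in Appendix A. Throughout, $C$ denotes a constant that may change from line to line.

## 2. A turning identity

### 2.1. Finite domains

A *domain* is a finite union of tiles homeomorphic to a closed disk. Each column carries a parameter $z\in[-\frac12,\frac12]$, and we put $u=\frac12-z$. The sides of a tile are paired as (SW)(NE), (SN)(WE) or (SE)(NW), with respective probabilities
$$a(u)=\frac{2(1-u)}{(1+u)(2-u)},\quad b(u)=\frac{u(1-u)}{(1+u)(2-u)},\quad c(u)=\frac{2u}{(1+u)(2-u)}.$$
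The model of Section 1 has all $z=0$.

Let $\pi$ be the pairing of the boundary points. For $i\ne j$, set $I_{ij}=1$ if $i,j,\pi(i),\pi(j)$ are distinct and in counterclockwise order, $I_{ij}=-1$ if they are distinct and in clockwise order, and $I_{ij}=0$ otherwise. Let $e_{ij}\pi$ be obtained from $\pi$ by pairing $i$ with $j$ and $\pi(i)$ with $\pi(j)$.

We measure turning in half-turns. A left turn counts $u$ on the first type of tile and $1-u$ on the third, and right turns count negatively. A crossing of two oriented passages has sign $+1$ if the second crosses the first from right to left, and $-1$ otherwise. Whitney's formula [14] says that, for a strand from $i$ to $j$,
$$\alpha_{ij}=\text{total turning}+2\sum_{\text{self-crossings}}\text{sign}$$
depends only on $i$ and $j$. (Changing the $z$'s alters the total turning only through the two endpoints.)

**(P1)** *For every function $F$ of the pairing,*
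$$\alpha_{ij}\,E[F(\pi);\,\pi(i)=j]=-2\,E[I_{ij}\,F(e_{ij}\pi)].\tag{2.1}$$

To prove this, attach a number $\xi_v$ to each tile $v$. If $\pi(i)=j$, let $\xi_v$ be the contribution of $v$ to $\alpha_{ij}$. Otherwise let it be twice the sign of the crossing at $v$ of the strands issued from $i$ and $j$, or zero if they do not cross there. Then $\sum_v\xi_v=\alpha_{ij}1_{\pi(i)=j}+2I_{ij}$. It suffices to show that $E[\xi_vF(e_{ij}\pi)]=0$ for every $v$.

Fix all tiles but $v$. We may assume that the strands from $i$ and $j$ both reach $v$, since $\xi_v=0$ otherwise. The other two sides of $v$ either lead to the boundary or are joined to each other. In both cases $e_{ij}\pi$ does not depend on the state of $v$, so we only need the mean of $\xi_v$.

If the two strands arrive at opposite sides, then $\xi_v=0$ in all three states. Otherwise one state joins them directly, say by a left turn $\phi\in\{u,1-u\}$. This state, the other non-crossing state and the crossing have weights proportional to
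$$2(1-\phi),\qquad2\phi,\qquad\phi(1-\phi).$$
The corresponding values of $\xi_v$ are $(\phi,0,-2)$ if the other two sides lead to the boundary, and $(\phi,-2(1-\phi),2)$ if they are joined. Both means vanish, which proves (P1).

Write $\alpha_i=\alpha_{i\pi(i)}$. When we sum (2.1) over $j$ with $F=1$, the two ends of each arch cancel on the right. Hence
$$E\,\alpha_i=0.\tag{2.2}$$

### 2.2. Consequences for strips

Take all $z=0$. A wall is *absorbing* if strands simply end on it. In a strip with absorbing walls all strands are finite, because a long enough block of identical non-crossing tiles cannot be passed. So (2.2) extends to strips by exhaustion.

Let $\Theta_n$ be the mean number of strands joining the bottom to the left wall of a semi-infinite strip of width $n$. In the half-plane, let $p_n(r)$ be the probability that the strand from $x$ ends at $x+r$, $r>0$, using only the first $n$ rows. Let $\kappa_n$ be the probability that it leaves these rows.

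Sum (2.2) over the lowest $M$ points of the left wall, and let $M\to\infty$. An arch going up that wall has $\alpha=1$, a strand to the bottom has $\alpha=-\frac12$, and a strand to the right wall has $\alpha=0$. This gives
$$\sum_{r>0}r\,p_n(r)=\tfrac12\Theta_n.\tag{2.3}$$

Now take an infinite strip whose right wall has one step, the width being $n$ below it and $n+1$ above. Sum (2.2) over the points of the left wall at heights in $(-M,M)$. By (2.3) and dominated convergence, the strand issued from the step reaches the left wall with probability $\Theta_{n+1}-\Theta_n$. It can do so by turning left at once and then crossing the $n$ columns. Hence $\frac49\kappa_n\le\Theta_{n+1}-\Theta_n$. As $\kappa_n$ decreases,
$$n\kappa_n\le\tfrac94\Theta_{n+1}.\tag{2.4}$$

Finally, let $q(r)$ be the probability that a half-plane strand goes farther than $r$ from its starting point. A strand that stays in the first $n$ rows and moves $2n+1$ to the right crosses at least $n$ different vertical strips of width $n$. Each such strip has on average at most $n\kappa_n$ left-to-right crossings starting in these rows. By translation invariance, the probability of such a strand is at most $\kappa_n$. Therefore
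$$q(4n)\le3\kappa_n.\tag{2.5}$$

## 3. The inhomogeneous model with absorbing boundaries

### 3.1. Transfer matrix and basic relations

Consider the semi-infinite strip with parameters $z_1,\dots,z_n$. Each bottom point is paired with another one or attached to one of the two walls. Let $P_n(z)$ be the vector of probabilities of these link patterns. It is the normalized fixed vector of the transfer matrix that adds a row.

Let $z$ lie in the closed cube $[-\frac12,\frac12]^n$. With positive probability, a block of $n+1$ rows repeats a single non-crossing tile in each column. Such a block erases the previous pattern, so the eigenvalue 1 is simple. Thus $P_n$ is a rational function, regular at every point of the cube.

The generator $f_i$ exchanges the points $i$ and $i+1$, and $e_i=e_{i,i+1}$. The generators $e_0$ and $e_n$ cut the link at the first or last point and attach both ends to the adjacent wall. Put
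$$\check R_i(v)=a(v)+b(v)f_i+c(v)e_i,\qquad\check K_{0,n}(v)=\frac{1-2v+4v\,e_{0,n}}{1+2v}.$$
These operators satisfy the unitarity, Yang–Baxter and reflection equations [6, Sect. 2]. As $\check K_{0,n}(\frac12)=e_{0,n}$, two rows of our strip form Sklyanin's transfer matrix [15] at spectral parameter $\frac12$. The intertwining argument of Ref. [4, Sect. 2.2] then gives
$$\begin{aligned}P_n(\dots,z_{i+1},z_i,\dots)&=\check R_i(z_i-z_{i+1})P_n(z),\\ P_n(-z_1,\dots)&=\check K_0(-z_1)P_n(z),\\ P_n(\dots,-z_n)&=\check K_n(z_n)P_n(z).\end{aligned}\tag{3.1}$$

We also have two recursion relations.

* At $z_{i+1}=z_i+1$, the vector $P_n$ is $P_{n-2}$ with a little arch $(i,i+1)$ inserted. Indeed, this insertion intertwines the transfer matrices [4, Sect. 2.2].
* At $z_1=\frac12$, it is $P_{n-1}$ with a first point attached to the left wall, since the first column is then frozen and acts as a wall. The same holds on the right at $z_n=-\frac12$.

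Let $\mathcal H$ be the family of the $2n^2$ hyperplanes $\pm z_i\pm z_j=1$ and $z_i=\pm\frac12$.

### 3.2. A Pfaffian

Put $B(x,y)=(1-(x-y)^2)(1-(x+y)^2)$, and define
$$Z_n(z;t)=\prod_{i<j}\frac{B(z_i,z_j)}{z_j^2-z_i^2}\ \operatorname{Pf}\left[\frac{z_j^2-z_i^2}{2}\left(\frac{5-2z_i^2-2z_j^2}{B(z_i,z_j)}+4t\right)\right].\tag{3.2}$$
For odd $n$ the matrix is bordered by a last column with entries $1+2t(\frac14-z_i^2)$. Pfaffians of this kind, at $t=0$, occur as sum rules in Ref. [6].

Eq. (3.2) is a symmetric polynomial in the $z_i^2$. We write $Z_n$ for its value at $t=0$, which has degree at most $n(n-1)$. Its $t$-derivative at 0 has degree at most $n(n-1)+2$. Expanding the Pfaffian gives, up to non-zero constants,
$$\begin{aligned}Z_n(y,y+1,z';t)&=d(y)\,Z_{n-2}(z';t),\\ Z_n(\tfrac12,z';t)&=\prod_k(\tfrac94-z_k'^2)\,Z_{n-1}(z';t),\end{aligned}\tag{3.3}$$
where
$$d(y)=(1-2y)(3+2y)\prod_k\big((y+2)^2-z_k'^2\big)\big((y-1)^2-z_k'^2\big).$$

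### 3.3. Degree of the ground state

**(P2)** *The vector $\Psi_n=Z_n^2P_n$ is a polynomial of degree at most $2n^2-n$.*

Ref. [6] gives full proofs of polynomiality only for other boundary conditions, so we prove (P2) directly, by induction. It holds for $n=0$, and for $n=1$, where $P_1=(\frac12+z_1,\frac12-z_1)$. Let $n\ge2$. Every hyperplane of $\mathcal H$ meets the cube, so $\Psi_n$ can be restricted to it.

*(i) The restrictions are polynomials of degree less than $2n^2-n$.* To reach $\pm z_i\pm z_j=1$, insert a little arch with parameters $(y,y+1)$. Use (3.1) to move its legs apart and, if necessary, to reflect each leg on its own wall. The legs never cross each other, and the denominators produced divide $d(y)$. By (3.3), the restriction is $d(y)$ times a polynomial, and has degree at most $2n^2-n-2$. Likewise, the restriction to $z_i=\pm\frac12$ is $\prod_{k\ne i}(\frac94-z_k^2)$ times a polynomial, and has degree at most $2n^2-n-1$.

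*(ii) The restrictions are compatible.* If the intersection of two hyperplanes meets the cube, then $\Psi_n$ is regular at its generic point. Up to signs and permutations, the other non-empty intersections are
$$(z_i,z_j,z_k)=(y,y+1,y+2),\qquad(z_i,z_j)=(\tfrac12,\tfrac32),\qquad(z_i,z_j)=(0,1).$$
Each lies on exactly two hyperplanes. On the first two, both restrictions vanish by (i). For the third, the two hyperplanes are exchanged by $z_i\to-z_i$. Implement this by taking line $i$ to the wall away from line $j$ and back. The resulting operator is generically regular on the intersection, and equals the identity there by unitarity. So the restrictions agree.

*(iii) They extend to a polynomial $\Phi$ of degree at most $2n^2-n$.* Homogenize them to this degree. By (i) they vanish at infinity, so they also agree where two parallel hyperplanes meet. Suppose that $\Phi$ is already correct on the hyperplanes $\ell_1=0,\dots,\ell_{k-1}=0$. By (ii), its error on $\ell_k=0$ is divisible by $\ell_1\cdots\ell_{k-1}$. Adding a multiple of this product corrects it, and we continue.

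*(iv) We have $\Phi=\Psi_n$.* Substitute $\Phi$ in (3.1) and clear denominators. The defects vanish on $\mathcal H$, and the first one also on $z_i=z_{i+1}$. Their degrees are at most $2n^2-n+2$ for the first and $2n^2-n+1$ for the others, so they vanish identically.

Thus $\Phi$ is fixed by the operator that takes line 1 to both walls and back. At $z=(w,0,\dots,0)$ with $0<w<\frac12$, this operator is stochastic and contains every generator with positive weight. It has a single closed class, since all points can be attached to the left wall. Its fixed space is therefore generically one-dimensional, and $\Phi=\lambda P_n$, where $\lambda$ is the sum of the entries of $\Phi$. Finally $\lambda-Z_n^2$ vanishes on $\mathcal H$, hence identically.

### 3.4. Symmetries

Let $\sigma_k$ be $1$ or $-1$ if point $k$ is attached to the left or right wall, and $0$ otherwise. Define
$$\Theta_n(z)=E\sum_k\left(\tfrac12\sigma_k^2-z_k\sigma_k\right).$$
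Then $\Theta_n(0)=\Theta_n$. We claim that $\Theta_n(z)$ is symmetric and even in each variable. It suffices to check this in the open cube. There $\alpha_k=\frac12\sigma_k-z_k$ if $k$ is attached to a wall, and $\alpha_k=z_j-z_k-\operatorname{sgn}(j-k)$ if it is paired with $j$.

Applying the second line of (3.1) to the three possibilities for point 1, we find
$$\Theta_n(-z_1,\dots)-\Theta_n(z)=\frac{4z_1}{1-2z_1}E\alpha_1=0.$$

Next, call two adjacent points 1 and 2, and put $v=z_1-z_2$. Exchanging their parameters changes $\Theta_n$ by $c(v)\,E[(1-v)(\sigma_1-\sigma_2)+\Delta]$. Here $\Delta=z_1\sigma_1+z_2\sigma_2-1$ if both points are attached to walls. If only one of them, $k$, is attached and the other is paired with $j$, then $\Delta=\sigma_k(z_k-z_j)$. Otherwise $\Delta=0$. In each case
$$(1-v)(\sigma_1-\sigma_2)+\Delta=2(\sigma_1-\sigma_2)I_{12}-\sigma_1\alpha_2-\sigma_2\alpha_1.\tag{3.4}$$

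Sum (2.1) over $j$, with $i=1$ and $F=\sigma_2$. All strands cancel except the one through point 2, and we get $E[\sigma_2\alpha_1]=2E[\sigma_1I_{12}]$. Similarly $E[\sigma_1\alpha_2]=-2E[\sigma_2I_{12}]$. So (3.4) has mean zero, and the claim follows.

### 3.5. Sum rule

We have
$$\Theta_n(z)=\partial_t\log Z_n(z;t)\big|_{t=0}.\tag{3.5}$$
For $n=0$ both sides vanish, and for $n=1$ both equal $\frac12-2z_1^2$. By the recursion relations, (3.3) and the symmetries, both sides reduce on each hyperplane of $\mathcal H$ to their values in smaller size. By (P2), their difference times $Z_n^2$ is a polynomial of degree less than $2n^2$ when $n\ge2$. It therefore vanishes by induction.

To take the homogeneous limit, introduce the probability densities
$$w_x(k)=(\tfrac14-x^2)\frac{\sinh kx}{x}\,e^{-k/2},\qquad k>0.$$
Elementary integration gives
$$\iint\operatorname{sgn}(l-k)\,w_x(k)w_y(l)\,dk\,dl=\frac{(y^2-x^2)(5-2x^2-2y^2)}{2B(x,y)}.$$
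Adding to $w_x$ a mass $2t(\frac14-x^2)$ at $k=0$ produces the $t$-dependent terms of (3.2). By de Bruijn's formula [16], the Pfaffian is then the integral of $\det(w_{z_i}(k_a))$ over $k_1<\dots<k_n$.

Let $z\to0$ and put $\lambda=k^2$. Then $Z_n(0;t)$ is proportional to the integral of $\prod_{a<b}|\lambda_a-\lambda_b|$ against $n$ copies of $e^{-\sqrt\lambda/2}d\lambda+4t\,\delta_0$. So $\Theta_n$ is four times the one-point density at $\lambda=0$. Translating all the $\lambda_a$ shows that this density is $E\sum_a1/(4\sqrt{\lambda_a})$. Hence
$$\Theta_n=E\sum_{a=1}^n\frac1{k_a},\tag{3.6}$$
where $0<k_1<\dots<k_n$ have density proportional to $\prod_ak_ae^{-k_a/2}\prod_{a<b}(k_b^2-k_a^2)$.

### 3.6. Asymptotics

We now show that
$$\Theta_n\sim\frac{\log^2n}{2\pi^2}.\tag{3.7}$$
For $t>0$ put
$$G=\sum_a\frac{t}{k_a^2+t^2},\qquad G_2=\sum_a\frac{t^2}{(k_a^2+t^2)^2},\qquad J(t)=E\sum_a\frac1{k_a}\arctan\frac{k_a}t,$$
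and $g=EG$. Then $tJ'=-g$ and $J(0)=\frac\pi2\Theta_n$. Integration by parts along the vector field $\sum_a\frac{\lambda_a}{\lambda_a+t^2}\partial_{\lambda_a}$ gives
$$E[G^2+G_2]=\frac12E\sum_a\frac{k_a}{k_a^2+t^2}.\tag{3.8}$$

For a density $e^{-V}$ with $V$ strictly convex on a convex set, the Brascamp–Lieb inequality [17] reads $\operatorname{Var}G\le E\langle\nabla G,(V'')^{-1}\nabla G\rangle$. Here $V''\ge\operatorname{diag}(k_a^{-2})$, so $\operatorname{Var}G\le4EG_2\le4g/t$. For $\phi=\arctan(k/t)$ we have $\sin^2\phi\le\phi$ and $|\sin^2\phi-2\phi/\pi|\le C\sin\phi\cos\phi$. Thus (3.8) yields
$$g^2\le J\quad(t>0),\qquad g^2=J/\pi+O(g)\quad(t\ge1).$$

By scaling, $E\sum k_a=2n(n+1)$. With $x/(1+x)\le\arctan x\le x$ and Jensen's inequality, this gives $\frac15\le J(n)\le1$.

View $y=\sqrt J$ as a function of $\log(n/t)$. Its derivative $g/2y$ is always at most 1. For $1\le t\le n$ the derivative is bounded below by a positive constant and equals $\frac1{2\sqrt\pi}+O(1/y)$. It follows that $J(1/\log n)\sim\frac1{4\pi}\log^2n$.

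Lastly, (3.8) gives $E\#\{a:k_a\le x\}\le2\Theta_nx^2$. Splitting the sum at $k_a=\sqrt t$, we get
$$J(0)-J(t)=E\sum_a\frac1{k_a}\arctan\frac t{k_a}\le C\Theta_n\sqrt t.$$
Taking $t=1/\log n$ proves (3.7).

## 4. The model on the half-plane

### 4.1. Basic relations

From now on all $z=0$. By (2.4), (2.5) and (3.7),
$$q(r)\le Cr^{-1}\log^2r\qquad(r\ge2).\tag{4.1}$$
In particular all strands from the boundary are finite. Let $p(r)=P(\pi(x)=x+r)$ for $r>0$, and put
$$m(n)=EU_n=\sum_r\min(r,n)\,p(r).$$
For any $n'$, Eq. (2.3) gives
$$\tfrac12\Theta_{n'}-n'\kappa_n\le m(n)\le\tfrac12\Theta_{n'}+n\kappa_{n'}.$$
For the lower bound, note that $\sum_r(r-n)_+p_{n'}(r)$ counts the arches that pass over $(0,n)$ within the first $n'$ rows. Taking $n'$ close to $n\log^{\pm2}n$, we obtain
$$m(n)\sim\frac{\log^2n}{4\pi^2}.\tag{4.2}$$
Consequently $\delta(\rho)=\sum_rp(r)\min(r^2/\rho,\rho)$ satisfies
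$$\delta(\rho)=o(m(\rho)),\qquad\int_1^n\delta(\rho)\frac{d\rho}\rho\le2m(n).\tag{4.3}$$

Passing to the limit from rectangles, (2.1) becomes
$$\operatorname{sgn}(j-i)\,E[F(\pi);\,\pi(i)=j]=2E[I_{ij}F(e_{ij}\pi)].\tag{4.4}$$
This holds first for local $F$, and hence for all bounded measurable $F$.

We may sum (4.4) over all $i$ at fixed $j$, with bounded weights. To see this, cut the boundary of a rectangle at the top, and sum (2.1) with $F=1$ over the points preceding $j$. By Fatou's lemma, the mean number of arches that pass over $j$ and cross the arch of $j$ is at most $\frac12$. Translation invariance gives the same bound at the other end of that arch. Hence $E\sum_i|I_{ij}|<\infty$.

Fix $A=(0,n)$, and drop the index $n$ from $U,U'$. A *bridge* is an arch with exactly one end in $A$. It is a left or right bridge according to the position of its other end. Let $X$ count the crossings of left bridges with right bridges. Let $\Gamma$ and $\Gamma'$ count the crossings of left and right bridges with arches passing over all of $A$. Thus $\Sigma=X+\Gamma+\Gamma'$ counts the crossing pairs whose four ends meet each of $(-\infty,0)$, $A$ and $(n,\infty)$.

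Put $D=U-U'$, and sum (4.4) over $i<0$ and $j\in A$, with weight $F(D)$. A crossing pair with no end beyond $n$ contributes nothing or two opposite terms. A pair counted by $\Sigma$ contributes one term. The reconnection changes $D$ only for the pairs counted by $\Gamma'$. This identity and its mirror image read
$$\begin{aligned}E[UF(D)]&=2E[(X+\Gamma)F(D)+\Gamma'F(D+2)],\\ E[U'F(D)]&=2E[(X+\Gamma')F(D)+\Gamma F(D-2)].\end{aligned}\tag{4.5}$$
In particular,
$$E\Sigma=\tfrac12m(n),\qquad ED^2=4E(\Gamma+\Gamma')\le2m(n).\tag{4.6}$$

### 4.2. Concentration of the number of bridges

**(P3)** *$U_n/m(n)$ and $U_n'/m(n)$ tend to 1 in $L^2$.*

Take integers $n\le r\le R$. Let $V_s$ count the left bridges of $(s,s+n)$ whose strand stays within distance $r$ of its end in that interval. Let $D_s$ be the variable $D$ of the interval $(s,2R)$. For $0\le s<R$ we have $V_s\le U'_{2R}+D_s$.

Fix $b>m(2R)$ and $M>0$, and put $Q_s=\min((V_s-b)_+^2,M)$. The event $U'_{2R}\le b$ has probability at least $1-m(2R)/b$, and on it $Q_s\le D_s^2$ for every $s$. The sequence $Q_s$ is stationary with dependence range $O(r)$. Its average over $0\le s<R$ therefore has variance $O(M^2r/R)$. With (4.6), this gives
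$$\Big(1-\frac{m(2R)}b\Big)EQ_0\le2m(2R)+CM\sqrt{r/R}.\tag{4.7}$$

First choose $r=n^3$, $R=n^7$, $M=n^2$ and $b=2m(2R)$. Then $E(V_0-b)_+^2\le Cm(n)$, while $E(U-V_0)^2\le n^2q(r)\to0$. So $U^2/m(n)^2$ is uniformly integrable.

Next choose $r\sim n\log^3n$, $R\sim r\log n$, $M=m(n)^2$ and $b=(1+\epsilon)m(n)$. Then (4.7) and $nq(r)\to0$ give $P(U>(1+2\epsilon)m(n))\to0$. As $EU=m(n)$, this proves (P3) for $U$. The statement for $U'$ follows by reflection.

### 4.3. Energy identities

For an arch $c=(a,b)$ with $a<b$, write $\Delta_cg=g(b)-g(a)$. Define the random Dirichlet form
$$\mathcal E(f,g)=\sum_c\Delta_cf\,\Delta_cg,\qquad\mathcal E(f)=\mathcal E(f,f).$$
Set $\epsilon_c=1$ for a left bridge, $\epsilon_c=-1$ for a right bridge, and $\epsilon_c=0$ otherwise. Define
$$h_c=-\epsilon_c1_{(a,b)},\qquad h=\sum_ch_c,$$
where the interval $(a,b)$ is open. Then
$$h(\pi(j))-h(j)=\sum_{i\notin A}I_{ij}=-\sum_{i\in A}I_{ij}.$$
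Hence, for bounded $g$,
$$\sum_{i\notin A,\,j\in A}I_{ij}\,(g(i)+g(j))=-\mathcal E(g,h).\tag{4.8}$$
If $c$ is not a bridge, $|\Delta_ch|$ is the number of bridges that cross it. Let $\Xi$ be the sum of these numbers.

**(P4)** *For every bounded deterministic $g$,*
$$E\,\mathcal E(g,h)=-\tfrac12E\sum_{c=(a,b)}\epsilon_c\,(g(a)+g(b)).\tag{4.9}$$
*Moreover,*
$$E[\mathcal E(h)-\Xi]=E\Big[\binom U2+\binom{U'}2+X\Big],\tag{4.10}$$
$$E\sum_{c\subset A}|\Delta_ch|\le2E(U+U')^2.\tag{4.11}$$

Eq. (4.9) is immediate from (4.4) and (4.8).

For (4.10), sum (4.4) over $i\notin A$ and $j\in A$, with $F=h(i)+h(j)$. On the left, two overlapping bridges $c,c'$ contribute $-2\epsilon_c\epsilon_{c'}$. The left side is thus $-E[U(U-1)+U'(U'-1)-2X]$.

On the right, $h$ is evaluated in the pattern $e_{ij}\pi$. Let $Y$ count the crossing pairs of bridges of the same kind. Applying (4.8) to each crossing pair, the arches untouched by $e_{ij}$ contribute
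$$-\sum_{c,c'}\Delta_ch_{c'}\,(\Delta_ch-\Delta_ch_{c'})=-\mathcal E(h)+\Xi+2X+2Y.$$
The new arch $\{\pi(i),\pi(j)\}$ contributes only if it is a bridge passing over $i$ and $j$. This happens once for each pair counted by $Y$, with value $-2$. The right side is therefore $2E[-\mathcal E(h)+\Xi+2X]$, and (4.10) follows.

For (4.11), sum (4.4) over all $i$ and $j\in A$, with $F=h(j)$. The left side is $E\sum_{c\subset A}|\Delta_ch|$, plus bridge terms bounded by $E(U+U')^2$. On the right, the untouched arches cancel between $i$ and $\pi(i)$. The new arch again has to be a bridge passing over $i$ and $j$. If $i\in A$, the terms $(i,j)$ and $(j,i)$ cancel. What remains is bounded by $2EY\le E(U+U')^2$.

### 4.4. The case of equality

Write $L=\log n$ and $m=m(n)$. We compare $h$ with the deterministic function $v(x)=v_0(x)-v_0(n-x)$, where
$$v_0(x)=\frac1{4\pi^2}\left(\log^2\min(2|x|,n)-L^2\right).$$
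We claim that
$$E[\mathcal E(h)-\Xi]\sim m^2,\qquad E\,\mathcal E(v,h)\sim m^2,\qquad E\,\mathcal E(v)\le(1+o(1))m^2.\tag{4.12}$$

The first relation follows from (4.10), (P3) and (4.6).

For the second, use (4.9). On average only $o(m)$ bridges are longer than $n/2$, so we may disregard them. A left bridge has its inner end at $k-\frac12$ with probability $m(k)-m(k-1)$. By (4.2), each of the four kinds of bridge ends then contributes
$$\tfrac12\sum_{k\le n/2}\big(m(n)-m(k)\big)\big(m(k)-m(k-1)\big)+o(m^2)\sim\tfrac14m^2.$$

For the third, use $\int_{\mathbb R}\log^2|1+1/t|\,dt=\pi^2$. As $r\to\infty$, uniformly in $n$,
$$\sum_x\big(v_0(x+r)-v_0(x)\big)^2\le(1+o(1))\,\pi^2r\Big(\frac{\log r}{2\pi^2}\Big)^2\sim r\,m(r).$$
This is where the exact constant in (4.2) is needed. The same sum is always $O(nL^2)$. Summation by parts, with (4.2) and (4.3), gives $E\mathcal E(v_0)\le(\frac12+o(1))m^2$. The two parts of $v$ have disjoint supports, and their cross term is $O(L^2\delta(n))=o(m^2)$. This proves (4.12).

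Expanding the square, we obtain
$$E[\mathcal E(h-v)-\Xi]\le o(m^2).\tag{4.13}$$

It remains to absorb $\Xi$. For an arch, let $r$ be its length and $d$ the distance of its pair of ends from $\{0,n\}$. Call it *far* if $d\ge n/2$, *tiny* if it is not far and $r\le L^{-3/2}d$, and *ordinary* otherwise. Since $h$ is integer valued, $(\Delta_ch)^2\ge|\Delta_ch|$.

* A far arch has $\Delta_cv=0$, so it contributes non-negatively to (4.13).
* A tiny arch has $|\Delta_cv|\le CL^{-1/2}$, and contributes at least $-2|\Delta_ch||\Delta_cv|$. Applying (4.11) to $(-n,0)$, $A$ and $(n,2n)$ gives $E\sum_{\rm tiny}|\Delta_ch|=O(m^2)$. The total contribution is at least $-o(m^2)$.
* An ordinary arch contributes at least $\frac12(\Delta_c(h-v))^2-\frac12-|\Delta_cv|$. Their mean number is $O(L^{3/2}m)=o(m^2)$. By Cauchy–Schwarz and (4.12), $E\sum_{\rm ord}|\Delta_cv|=o(m^2)$ as well.

We conclude that
$$E\sum_{\rm ord}\big(\Delta_c(h-v)\big)^2=o(L^4),\qquad E\sum_{\rm tiny}|\Delta_ch|=O(L^4).\tag{4.14}$$

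### 4.5. The scaling limit

For $\sqrt n\le\rho\le n/L^3$, put $K=\frac1{2\pi}\log\rho$ and $f_\rho(x)=f(x/\rho)$. Let $\langle\cdot\rangle$ denote the average over this range with respect to $d\rho/\rho$. Fix $f,\psi\in C_c^\infty(\mathbb R)$. We will show that
$$\Big\langle E\big|K^{-1}\mathcal E(f_\rho,\psi_\rho)-\mathcal E_0(f,\psi)\big|\Big\rangle\to0,\tag{4.15}$$
where
$$\mathcal E_0(f,\psi)=\frac1\pi\iint_{a<b}\frac{(f(b)-f(a))(\psi(b)-\psi(a))}{(b-a)^2}\,da\,db.$$
Suppose that both functions are supported in $[-W,W]$. The bounds in steps (i)–(iii) depend only on $W$ and on the Lipschitz constants.

*(i) Replacing $h$ by $v$.* We have $|\Delta_c\psi_\rho|\le C\beta_\rho(c)$, where $\beta_\rho(c)=\min(1,r/\rho)$ if $c$ has an end in $[-W\rho,W\rho]$, and $\beta_\rho(c)=0$ otherwise. Put $\lambda_c=\log(1+\min(r,n)/d)$. Then
$$\int\beta_\rho(c)\frac{d\rho}\rho\le C\lambda_c,\qquad E\sum_c(\lambda_c^2+\lambda_c^3)\le Cm.$$
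For ordinary arches use (4.14) and Cauchy–Schwarz. For tiny ones use (4.14), $\lambda_c\le L^{-3/2}$ and $|\Delta_cv|\le CL\lambda_c$. We find
$$\Big\langle E\sum_c|\Delta_c(h-v)|\,\beta_\rho(c)\Big\rangle=o(L^2).\tag{4.16}$$

*(ii) Replacing $v$ by a logarithm.* Put $\zeta=\log(2|x|/\rho)$. For $|x|\le n/2$ we have $v=\text{const}+\frac K\pi\zeta+\frac1{4\pi^2}\zeta^2$. For an arch within this range,
$$\int|\Delta_c\zeta^2|\,\beta_\rho(c)\frac{d\rho}\rho\le C(\lambda_c^2+\lambda_c^3).$$
By (4.1), the arches from $[-W\rho,W\rho]$ that leave this range contribute $O(L)$ for every $\rho$. Hence (4.16) also holds with $\frac K\pi\log|x|$ in place of $v$.

*(iii) Inserting a weight.* Let $\ell=\mathcal E(f_\rho,\psi_\rho)$, and let $F$ be $\ell/K-\mathcal E_0(f,\psi)$ truncated to $[-1,1]$. We claim that
$$E[F\,\mathcal E(\psi_\rho,h)]=-\tfrac12E\Big[F\sum_{c=(a,b)}\epsilon_c(\psi_\rho(a)+\psi_\rho(b))\Big]+O(L).\tag{4.17}$$
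By (4.4) and (4.8), the error is at most
$$\frac CK\,E\sum_{i\notin A,\,j\in A}|I_{ij}|\,|\ell(e_{ij}\pi)-\ell(\pi)|.$$

Consider a crossing pair with ends $x_1<x_2<x_3<x_4$. Let $n_k$ be the number of integers $t\in(x_k,x_{k+1})$ with $|t|\le W\rho+1$. Some $s\in\{0,n\}$ lies between $i$ and $j$.

* If the reconnection produces $(x_1,x_2),(x_3,x_4)$, then $s\notin(x_2,x_3)$, and $\ell$ changes by at most $Cn_2/\rho$.
* If it produces $(x_2,x_3),(x_1,x_4)$, then $\ell$ changes by at most $C\min(n_1,n_3)/\rho$.

In both cases the change is at most $C/\rho$ times the number of these $t$ for which the pair is counted by the variable $\Sigma$ of the interval between $s$ and $t$. By (4.6), the error is $O(m/K)=O(L)$, as claimed.

On average, all but $o(m)$ of the bridges contributing to the right side of (4.17) have both ends within $\rho/L$ of the origin. By (P3), this side equals $-\psi(0)K^2EF+o(L^2)$. We now use (i) and (ii), and translate the origin. For integers $|t|\le C\rho$ we obtain
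$$\Big|E\Big[F\,K^{-1}\mathcal E\big(-\tfrac1\pi\log|\cdot-t|,\psi_\rho\big)\Big]-\psi(t/\rho)\,EF\Big|\le\varepsilon(\rho),\tag{4.18}$$
where $\varepsilon$ does not depend on $t$ and $\langle\varepsilon\rangle\to0$.

*(iv) Superposing logarithms.* Take $\eta\in C_c^\infty$ and put $\tilde f=-\frac1\pi\log|\cdot|*\eta'$. Then $\mathcal E_0(\tilde f,\psi)=\int\eta'\psi$. Up to sign, $\tilde f$ is the Hilbert transform of $\eta$. This transform is unitary on the Sobolev space $H^2$, so we can choose $\eta$ with $\|f-\tilde f\|_\infty+\|f'-\tilde f'\|_\infty<\epsilon$.

Multiply (4.18) by $\eta_\rho(t+\frac12)-\eta_\rho(t-\frac12)$ and sum over $t$. The resulting combination of logarithms is a Riemann sum for $\tilde f_\rho$. For large $\rho$ it differs from $f_\rho$ by a function bounded by $2\epsilon$, with increments bounded by $2\epsilon r/\rho$. Replacing it by $f_\rho$ costs at most $C\epsilon\,\delta(\rho)/K$, whose average is $O(\epsilon)$ by (4.3). Letting $\epsilon\to0$, we get
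$$\big\langle E[F\,(\ell/K-\mathcal E_0(f,\psi))]\big\rangle\to0.$$
The integrand is $\min(y^2,|y|)$ with $y=\ell/K-\mathcal E_0(f,\psi)$, so this proves (4.15).

By (4.15), the scales at which the $L^1$ error exceeds any given $\epsilon$ have logarithmic density zero. A diagonal argument gives one set of density one on which the error tends to zero for a countable dense family of pairs $f,\psi$. When the support of $f$ lies to the left of that of $\psi$, we have $\mathcal E(f_\rho,\psi_\rho)=-\sum_{(a,b)}f_\rho(a)\psi_\rho(b)$. Approximating indicator functions from above and below gives (1.1), and lets us round the scales to integers. This proves (T1).

### 4.6. Fluctuations

First let $n\in\mathcal S$. Each of $X,\Gamma,\Gamma'$ is bounded below by finite sums of products of numbers of arches between disjoint intervals. By (T1), for every $\epsilon>0$, the ratio $X/m$ is with probability tending to one at least
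$$\frac1{\pi^2}\iint_{0<b<c<1}\frac{db\,dc}{c(1-b)}-\epsilon=\frac16-\epsilon.$$
The same holds for $\Gamma$ and $\Gamma'$, since a Möbius map permutes $0,1,\infty$. But $E(X+\Gamma+\Gamma')=m/2$. Hence each of the three ratios tends to $\frac16$ in $L^1$, and (4.6) gives $ED^2\sim\frac43m$.

The difference of the two equations (4.5) is a Stein identity [18]:
$$E[DF(D)]=2E\big[\Gamma\,(F(D)-F(D-2))+\Gamma'(F(D+2)-F(D))\big].\tag{4.19}$$
It shows that $\varphi(\lambda)=Ee^{i\lambda D/\sqrt m}$ satisfies $\varphi'=-\frac43\lambda\varphi+o(1)$, locally uniformly. This proves (T2) along $\mathcal S$.

We now remove this restriction. The variable $D$ of an interval $(s,t)$ is additive, so it has the form $\tau(s)-\tau(t)$ for a process $\tau$ with stationary increments. As $ED_n^2=o(n^2)$, the spectral theorem gives a positive measure $\nu$ on $[-\pi,\pi]\setminus\{0\}$ with
$$ED_n^2=\int|1-e^{ikn}|^2\,\nu(dk).$$
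Averaging (4.6) over $n\le\rho$ gives $\int\min(k^2\rho^2,1)\,\nu(dk)\le Cm(\rho)$.

Next average over $\rho\le n\le\rho'=\rho^{1+\epsilon}$, with weights $1/n$. The averaged kernel is $2+o(1)$ for $|k|\ge1/\rho$ and at most $2+o(1)$ everywhere. It is also $O_\epsilon(k^2\rho'^2/\log\rho)$. By (4.6), the integers outside $\mathcal S$ contribute negligibly to the average. Letting $\epsilon\to0$, we find
$$\nu(|k|\ge1/\rho)\sim\tfrac23m(\rho).\tag{4.20}$$

Put $r=\lfloor n^{1-2\epsilon}\rfloor$ and $\omega(s)=\tau(s)-\frac1r\sum_{j=0}^{r-1}\tau(s+j)$. For $n^{1-\epsilon}\le n'\le n$, Eq. (4.20) gives
$$E\big(D_{n'}-\omega(0)+\omega(n')\big)^2\le C\int\min\big(k^2n^2,1,(kr)^{-2}\big)\,\nu(dk)\le(C\epsilon+o(1))\,m.$$
The variable $\omega(s)$ is determined by the strands from $r$ consecutive points, and $r\,q(n'/4)\to0$. So, up to $o(1)$ in total variation, $\omega(0)-\omega(n')$ is the difference of two independent copies of $\omega(0)$. This law does not depend on $n'$. Compare $n'=n$ with an element $n'\in\mathcal S$, which exists in this range for large $n$, and let $\epsilon\to0$. The Gaussian limit follows for all $n$.

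Finally, (4.5) with $F=D^2$, together with (P3), gives $E[\Sigma D^2]\le Cm\sqrt{ED^4}+Cm$. Eq. (4.19) with $F=D^3$ gives $ED^4\le CE[\Sigma(D^2+1)]$. Hence $ED^4\le Cm^2$, and the variances converge too. With (4.2), this completes the proof of (T2).

## 5. Conclusion

We have determined the large-scale shape of the ground state of the crossing loop model at almost all scales. By (4.1), the strands from $O(n)$ consecutive points stay within distance $n\log^3n$ with probability tending to one. The convergence in probability in (T1), and the convergence in law in (T2), therefore also hold for the ground states of Refs. [3,4], on intervals that are this far from the walls or this small compared with the perimeter.

The exact solution entered only through (3.7). Since (4.13) is a sum over scales, it cannot detect a sparse set of bad ones. We expect that $\mathcal S$ can be taken to be all integers, as in (T2). The identity (P1) holds in every simply connected domain, and is a natural starting point for extending (1.1) to other shapes. Convergence of the strands themselves to Brownian excursions remains open.

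## Appendix A. Small sizes

For $n=1$, Eq. (3.6) gives $\Theta_1=\frac12$. Directly, $p_1(r)=(\frac49)^2(\frac19)^{r-1}$, so $\sum_rr\,p_1(r)=\frac14$, in agreement with (2.3).

For $n=2$, Eq. (3.5) reads
$$\Theta_2(z)=\frac{4B(z_1,z_2)}{5-2z_1^2-2z_2^2},$$
so $\Theta_2=\frac45$. Directly, the probability $x$ that the two bottom points are paired satisfies $x=\frac{16}{81}+\frac x{81}$. Hence $x=\frac15$ and $\Theta_2=1-x=\frac45$.

## References

[1] M. J. Martins, B. Nienhuis and R. Rietman, *An intersecting loop model as a solvable super spin chain*, Phys. Rev. Lett. 81 (1998) 504.

[2] J. de Gier and B. Nienhuis, *Brauer loops and the commuting variety*, math.AG/0410392.

[3] P. Di Francesco and P. Zinn-Justin, *Inhomogeneous model of crossing loops and multidegrees of some algebraic varieties*, math-ph/0412031.

[4] P. Di Francesco, *Inhomogeneous loop models with open boundaries*, math-ph/0504032.

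[5] A. Knutson and P. Zinn-Justin, *A scheme related to the Brauer loop model*, math.AG/0503224.

[6] A. Ponsaing and P. Zinn-Justin, *Type Ĉ Brauer loop schemes and loop model with boundaries*, arXiv:1410.0262.

[7] J. L. Jacobsen, N. Read and H. Saleur, *Dense loops, supersymmetry, and Goldstone phases in two dimensions*, Phys. Rev. Lett. 90 (2003) 090601.

[8] A. Nahum, P. Serna, A. M. Somoza and M. Ortuño, *Loop models with crossings*, arXiv:1303.2342.

[9] R. Lefevere and H. Tasaki, *Hierarchical Lorentz mirror model: normal transport and a universal 2/3 mean–variance law* (2026).

[10] G. Kozma and V. Sidoravicius, *Lower bound for the escape probability in the Lorentz mirror model on the lattice*, arXiv:1311.7437.

[11] L. Li, *Polynomial bound for the localization length of Lorentz mirror model on the 1D cylinder*, arXiv:2010.05900.

[12] H. Duminil-Copin and S. Smirnov, *The connective constant of the honeycomb lattice equals $\sqrt{2+\sqrt2}$*, Ann. of Math. 175 (2012) 1653.

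[13] D. Bernard and G. Felder, *Quantum group symmetries in two-dimensional lattice quantum field theory*, Nucl. Phys. B365 (1991) 98.

[14] H. Whitney, *On regular closed curves in the plane*, Compositio Math. 4 (1937) 276.

[15] E. Sklyanin, *Boundary conditions for integrable quantum systems*, J. Phys. A21 (1988) 2375.

[16] N. G. de Bruijn, *On some multiple integrals involving determinants*, J. Indian Math. Soc. 19 (1955) 133.

[17] H. J. Brascamp and E. H. Lieb, *On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems*, J. Funct. Anal. 22 (1976) 366.

[18] C. Stein, *Approximate Computation of Expectations*, IMS Lecture Notes 7 (1986).
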